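\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[Convex hypersurfaces under the Levi flow]{Convex real hypersurfaces
contract smoothly to points under the Levi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real hypersurface in $\C^n$ moves by the Levi flow if its normal speed is
the trace of its Levi form. This degenerate counterpart of the mean curvature
flow has smooth solutions for a short time, by a theorem of Huisken and
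Klingenberg. We decide whether Huisken's theorem on convex hypersurfaces
carries over to it. Every smooth closed convex hypersurface stays smooth until
it contracts to a single point, but it need not become round: near the sphere,
the limit shapes are exactly the ellipsoids $|z|^2+\Re Q(z)=1$, with $Q$ a
small holomorphic quadratic form. We also show that a strictly pseudoconvex
hypersurface may contract to a torus when $n=2$, and may lose pseudoconvexity
when $n\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\C^n$, $n\geq2$, be a smooth, closed, connected real
hypersurface, with outer unit normal $\nu$ and second fundamental form $h$. Its
complex tangent bundle $\HH=TM\cap J(TM)$ has real rank $m:=2n-2$, and
\[
F:=\tr(h|_{\HH})=\tr h-h(J\nu,J\nu)
\]
is, up to normalization, the trace of its Levi form. The \emph{Levi flow} is
the equation
\begin{equation}\label{flow}
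\partial_tX=-F\nu
\end{equation}
for a family of immersions $X(\cdot,t):M\to\C^n$, with images $M_t$. It differs
from the mean curvature flow in having no diffusion in the direction $J\nu$.

The equation has been approached in two ways. Slodkowski and Tomassini
\cite{ST1,ST2} developed a weak, level set theory in $\C^2$, which was later
extended to sets with a fixed part in $\C^n$ \cite{To1} and to the projective
plane \cite{To2}. Huisken and Klingenberg \cite{HK} proved that \emph{every
smooth closed immersed hypersurface is the initial value of a smooth solution
of \eqref{flow} on a short time interval}. Such a solution is unique, by the
maximum principle for normal graphs, and we write $[0,t_*)$ for its maximal
interval of existence. For the mean curvature flow, the basic result on what
happens at $t_*$ is Huisken's theorem \cite{Hu}: a convex hypersurface stays
smooth, contracts to a point, and becomes round. To our knowledge, the
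corresponding question for \eqref{flow} has remained open. None of the three
conclusions is automatic, since other curvature flows can create singularities
on convex hypersurfaces or collapse them to segments \cite{AMZ}.\medskip

This paper answers the question in every dimension. The first two conclusions
hold, and the third fails because of the following hypersurfaces.

\begin{defn}
For a holomorphic quadratic form $Q$ on $\C^n$ with
$\|Q\|:=\max_{|z|=1}|Q(z)|<1$, we set $u_Q(z):=|z|^2+\Re Q(z)$ and
$E_Q:=\{u_Q=1\}$.
\end{defn}

These are the real ellipsoids in Webster's normal form \cite{We}. The answer is
contained in the next two theorems.

\begin{thm}\label{thm:1}
Let $M_0\subset\C^n$ be the smooth boundary of a convex body. Then $t_*$ is
finite, $M_t$ is uniformly convex for $0<t<t_*$, and $M_t$ converges to a
single point $z_*$ as $t\to t_*$.
\end{thm}

\begin{thm}\label{thm:2}
Every $E_Q$ shrinks homothetically under the Levi flow. Moreover, there are
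$\eta_0,C>0$, depending only on $n$, with the following property. Suppose that
the principal curvatures of $M_0$ lie in $[\frac12,2]$, and that
$|u_Q-1|\leq\delta$ on $M_0$, where $\|Q\|\leq\eta_0$ and
$0<\delta\leq\eta_0$. Then
\begin{equation}\label{rescaled}
\frac{M_t-z_*}{\sqrt{2m(t_*-t)}}\longrightarrow E_{Q_*}
\qquad\text{in $C^\infty$ as $t\to t_*$},
\end{equation}
for some $Q_*$ with $\|Q_*-Q\|\leq C\delta$.
\end{thm}

Thus limit shapes can be arbitrarily eccentric, and every $C^2$ neighborhood of
the sphere contains an open set of initial data whose limit shape is not round.
We expect \eqref{rescaled} to hold for all convex initial data, but we prove it
only near the sphere.

For the mean curvature flow, convexity and the sign of the speed are both
preserved. Here there is a third condition between these two, namely
pseudoconvexity. In $\C^2$ it coincides with $F\geq0$, and so it is preserved.
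To test it further we use Reinhardt hypersurfaces
\[
M_\Sigma:=\{z\in(\C\setminus0)^n:(\log|z_1|,\dots,\log|z_n|)\in\Sigma\},
\]
where $\Sigma\subset\R^n$ is a smooth, closed, connected hypersurface. For
$n=2$ these are the hypersurfaces with closed generating curve of
\cite{BE,DS}.

\begin{thm}\label{thm:3}
\begin{enumerate}
\item If $n=2$, every strictly pseudoconvex $M_\Sigma$ stays smooth until it
contracts to a totally real torus $\{|z_1|=r_1,\ |z_2|=r_2\}$.
\item If $n\geq3$, there is a strictly pseudoconvex $M_\Sigma$ whose evolution
fails to be pseudoconvex at some time $t<t_*$.
\end{enumerate}
\end{thm}

Two features of \eqref{flow} make up for the missing direction of diffusion.
First, in the equations for $h$ and its derivatives, the terms of highest order
always contain a derivative along $\HH$. This reduces regularity to a bound on
$h$, and lets us estimate the extreme principal curvatures. Second, $|z|^2+2mt$
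and all pluriharmonic functions satisfy one and the same linear heat equation
along any solution. This is the source of Theorem \ref{thm:2}.

\section{Analysis on the moving hypersurfaces}

A solution of \eqref{flow} comes with the objects listed below.
\begin{itemize}
\item The shape operator $A=d\nu$, so that $h(v,w)=\langle Av,w\rangle$, the
unit tangent field $T=J\nu$, and the function $s=h(T,T)$.
\item The orthogonal projection $P$ of $TM$ onto $\HH=T^\perp$, the skew
endomorphism $\phi=JP$, and a local orthonormal frame $e_1,\dots,e_m$ of $\HH$.
\item The Levi-Civita connection $\nabla$, and the tangential part $\nabla_t$
of the ambient time derivative. Both preserve the induced metric $g$. By the
Codazzi equation, $\nabla h$ is totally symmetric.
\item The restriction $\nabla_\HH$ of $\nabla$ to directions in $\HH$, and
\[
\Delta_\HH=\sum_a\nabla^2_{e_a,e_a},\qquad
\LL=\Delta_\HH+2\nabla_{\phi AT},\qquad
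S=\sum_a|Ae_a|^2=|PA|^2\geq\frac{F^2}{m}.
\]
\end{itemize}
Differentiating $T=J\nu$ and $Jw=\phi w-\langle w,T\rangle\nu$ gives
\begin{equation}\label{structure}
\nabla_vT=\phi Av,\qquad
(\nabla_v\phi)w=\langle w,T\rangle Av-h(v,w)T.
\end{equation}
In particular $\operatorname{div}T=\tr(\phi A)=0$, and
$\operatorname{div}P=-\phi AT$ lies in $\HH$.

\begin{prop}\label{prop:evol}
Let $G$ be a smooth function and $Y$ a smooth vector field on an open subset of
$\C^n$ containing the $M_t$, and put $\psi=\langle Y(X),\nu\rangle$. Then
\begin{align}
(\partial_t-\Delta_\HH)G(X)&=-\sum_aD^2G(e_a,e_a),\label{e:G}\\
(\partial_t-\LL)F&=SF,\label{e:F}\\
(\partial_t-\LL)\psi&=S\psi-2\sum_a\langle DY(e_a),Ae_a\rangle
-\Big\langle2DY(\phi AT)+\sum_aD^2Y(e_a,e_a),\nu\Big\rangle,\label{e:psi}
\end{align}
and, for every tangent vector $v$,
\begin{equation}\label{e:h}
\begin{split}
\big((\nabla_t-\LL)h\big)(v,v)={}&S\,h(v,v)-4\nabla h(\phi Av,v,T)+2s|Av|^2\\
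&-2\langle Av,T\rangle\langle A^2v,T\rangle-2h(\phi Av,\phi Av).
\end{split}
\end{equation}
\end{prop}

For the support function $\psi=\langle X-z_0,\nu\rangle$, equation
\eqref{e:psi} reads
\begin{equation}\label{e:supp}
(\partial_t-\LL)\psi=S\psi-2F.
\end{equation}
Since $\HH$ is $J$-invariant, the right side of \eqref{e:G} vanishes for
pluriharmonic $G$. Hence
\begin{equation}\label{caloric}
(\partial_t-\Delta_\HH)\big(u_Q(X)+2mt\big)=0.
\end{equation}
With $Q=0$, the maximum principle gives $2mt_*\leq\max_{M_0}|z|^2<\infty$.

\begin{proof}
Equation \eqref{e:G} follows from $\Delta_\HH X=-F\nu=\partial_tX$. For any
normal speed $F$ one has $\partial_t\nu=\nabla F$ and
$\nabla_th=\nabla^2F+F\langle A\cdot,A\cdot\rangle$. Thus
$\nabla_tT=\phi\nabla F$, and
\[
\partial_tF=\Delta_\HH F+SF-2h(T,\phi\nabla F),
\]
which is \eqref{e:F}. By \eqref{structure},
\begin{equation}\label{gradF}
\nabla_vF=\sum_a\nabla h(v,e_a,e_a)-2h(T,\phi Av).
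\end{equation}
Since $\Delta_\HH\nu=\sum_a(\nabla_{e_a}A)e_a-S\nu$, this gives
$\LL\nu=\nabla F-S\nu$, that is, $(\partial_t-\LL)\nu=S\nu$. The product rule
and \eqref{e:G} now yield \eqref{e:psi}.

Differentiating \eqref{gradF} with the help of \eqref{structure}, we find
\[
\begin{split}
\nabla^2_{v,v}F={}&\sum_a(\nabla^2_{v,v}h)(e_a,e_a)-4\nabla h(\phi Av,v,T)
+2\nabla h(\phi AT,v,v)\\
&-2h(\phi Av,\phi Av)-2\langle Av,T\rangle\langle A^2v,T\rangle+2s|Av|^2.
\end{split}
\]
Simons' identity
$(\nabla^2_{v,v}h)(w,w)=(\nabla^2_{w,w}h)(v,v)+h(v,v)|Aw|^2-h(w,w)|Av|^2$
turns the sum into $(\Delta_\HH h)(v,v)+S\,h(v,v)-F|Av|^2$. Adding $F|Av|^2$
gives \eqref{e:h}.
\end{proof}

Next we show that a bound on $h$ controls all its derivatives. Part (2) below
recovers the direction $T$ from brackets in $\HH$, as in Kohn's subelliptic
estimate and in the regularity theory of the Levi equation \cite{CLM}.

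\begin{prop}\label{prop:reg}
Consider a solution on $[0,t_1)$ such that $t_1$, $|h|$ and the area of $M_0$
are at most $K$.
\begin{enumerate}
\item Each $|\nabla^kh|$ is bounded on $[0,t_1)$ in terms of $n,k,K$ and bounds
for the derivatives of $h$ at $t=0$. The solution extends smoothly beyond
$t_1$.
\item If also $F\geq1/K$, then $|\nabla^kh|\leq C(n,k,K,\tau)$ for
$t\geq\tau>0$. The same bound holds for $|\nabla^kw|$ whenever $w$ is a smooth
function with $(\partial_t-\Delta_\HH)w=0$ and $|w|\leq1$.
\end{enumerate}
\end{prop}

\begin{proof}
We use $*$ for linear combinations of contractions formed with $g$, $T$ and
$\phi$. Give $\nabla^ih$ the weight $i+1$. Call a product
$\nabla^ih*\nabla^jh$ \emph{linked} if an index of the first factor is joined
to an index of the second by $\phi$.

We claim that $(\nabla_t-\Delta_\HH)\nabla^kh$ is a sum of terms of weight
$k+3$, each of which is linked or has at least three factors. For $k=0$ this is
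\eqref{e:h}. By \eqref{structure}, differentiation preserves this class of sums
and raises the weight by one. For any tensor $V$, the Gauss equation gives
\begin{equation}\label{commutator}
\big([\nabla_t-\Delta_\HH,\nabla]V\big)(v)
=-\nabla^2_{\phi Av,T}V-\nabla^2_{T,\phi Av}V
+\big(h*h*\nabla V+h*\nabla h*V+h*h*h*V\big)(v).
\end{equation}
The first two terms are linked when $V=\nabla^kh$, so the claim follows by
induction.

The tensor $\nabla^ih$ is symmetric up to terms with at least three factors. In
a linked product we may therefore move the index joined to $\phi$ to the
outermost derivative, which is then a derivative along $\HH$. For $k\geq1$ and
$U=\nabla^kh$ we obtain
\begin{equation}\label{e:U}
(\nabla_t-\Delta_\HH)U=h*\nabla_\HH U+\nabla_\HH h*U+h*h*U+R,
\end{equation}
where $R$ is a polynomial in the $\nabla^jh$ with $j<k$. Assume inductively
that these tensors are bounded in every $L^p$, $p<\infty$. For even $p\geq4$
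set
\[
I=\int_{M_t}|U|^p,\qquad D=\int_{M_t}|U|^{p-2}|\nabla_\HH U|^2.
\]
Pair \eqref{e:U} with $|U|^{p-2}U$ and integrate. Since
$\operatorname{div}P\in\HH$, the term $\Delta_\HH U$ contributes at most
$-D+C(DI)^{1/2}$. In the term $\nabla_\HH h*U$ we integrate by parts to take
the derivative off $h$. It then contributes at most $C(DI)^{1/2}+CI$, and so do
$h*\nabla_\HH U$, $h*h*U$ and the variation of the area element. Applying
H\"older's inequality to $R$, we get
\begin{equation}\label{energy}
I'\leq-D+C(I+1).
\end{equation}
Gronwall's lemma closes the induction.

Since $|h|\leq K$, each $M_t$ is covered by graphs of uniform size and slope.
Morrey's inequality, applied to $|U|^2$, turns the $L^p$ bounds into pointwise
ones. As in \cite[Section 8]{Hu}, $X(\cdot,t)$ then converges in $C^\infty$ to
an immersion as $t\to t_1$, and the flow can be restarted by \cite{HK}. This
proves (1).

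For (2), write $U=\nabla V$ and assume inductively that the lower derivatives,
including $V$, are bounded in every $L^p$ for times bounded away from $0$. Put
$I_\HH=\int|U|^{p-2}|\nabla_\HH V|^2$. One integration by parts gives
\[
I_\HH\leq C\int|V|\,|U|^{p-2}\big(|\nabla_\HH U|+|U|\big)
\leq CI^{\frac12-\frac1p}(D+I)^{\frac12}.
\]
Let $Z$ be the vector field defined by
$\langle Z,v\rangle=|U|^{p-2}\langle\nabla_TV,\nabla_vV\rangle$. By
\eqref{structure},
\[
\operatorname{div}(\phi Z)=F\langle Z,T\rangle-\langle Z,PAT\rangle
+\sum_a\langle\phi\nabla_{e_a}Z,e_a\rangle.
\]
When the derivative in the last sum falls on the factor $\nabla_vV$, only the
skew part of $\nabla^2V$ survives, and this is $h*h*V$. In the other terms of
the sum, that factor is a component of $\nabla_\HH V$. Integrating and using
$F\geq1/K$, we find
\[
\int|U|^{p-2}|\nabla_TV|^2\leq CI_\HH^{\frac12}(D+I)^{\frac12}+CI^{1-\frac1p}.
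\]
When $I\geq1$, the two estimates give
$I\leq CI^{\frac14-\frac1{2p}}(D+I)^{\frac34}$, so \eqref{energy} becomes
\[
I'\leq-cI^{1+\frac2{3p}}+CI.
\]
This bounds $I$ after any positive lapse of time, whatever its initial value,
and the bounds for $\nabla^kh$ follow as before.

Once these are known, \eqref{commutator} shows that $U=\nabla^kw$ satisfies
\[
|(\nabla_t-\Delta_\HH)U|\leq C|\nabla_\HH U|+C\sum_{j\leq k}|\nabla^jw|
\]
for times bounded away from $0$. The same argument therefore applies to $w$.
\end{proof}

\section{The bounds for the principal curvatures}

This section contains the proof of Theorem \ref{thm:1}. The obstacle to using
the maximum principle in \eqref{e:h} is the term $\nabla h(\phi Av,v,T)$, which
has no sign. We remove it by extending an eigenvector in a non-parallel way, a
device due to Andrews \cite{An}.

\begin{prop}\label{prop:eig}
Let $\lambda$ be the smallest principal curvature, and let $t_0>0$. Suppose
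that $f$ is smooth, that $f\leq\lambda$ near $(x_0,t_0)$ for $t\leq t_0$, and
that equality holds at $(x_0,t_0)$. If $e$ is a unit eigenvector for $\lambda$
at that point, then, at the same point,
\begin{equation}\label{e:lambda}
(\partial_t-\LL)f+4\lambda\langle e,T\rangle\nabla_{\phi e}f
\geq S\lambda+2\lambda^2\big(h(Pe,Pe)-h(\phi e,\phi e)\big).
\end{equation}
If $\lambda$ is the largest principal curvature and $f\geq\lambda$, the reverse
inequality holds.
\end{prop}

Neither convexity nor simplicity of $\lambda$ is assumed here.

\begin{proof}
Put $B=h-fg$ and $b=\langle e,T\rangle$. Extend $e$ to a vector field $v$ with
$\nabla_wv=-\lambda\langle\phi e,w\rangle T$ at $(x_0,t_0)$ for all $w$. The
function $B(v,v)$ is nonnegative and vanishes at that point, where also
$B(e,\cdot)=0$. Hence $(\partial_t-\LL)\big(B(v,v)\big)\leq0$ there, which
means that
\[
\begin{split}
\big((\nabla_t-\LL)B\big)(e,e)
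&\leq4\sum_a(\nabla_{e_a}B)(e,\nabla_{e_a}v)
+2\sum_aB(\nabla_{e_a}v,\nabla_{e_a}v)\\
&=-4\lambda\nabla h(\phi e,e,T)+4\lambda b\nabla_{\phi e}f
+2\lambda^2(1-b^2)(s-\lambda).
\end{split}
\]
By \eqref{e:h}, the left side equals
\[
S\lambda-4\lambda\nabla h(\phi e,e,T)
+2\lambda^2\big(s-\lambda b^2-h(\phi e,\phi e)\big)-(\partial_t-\LL)f.
\]
The terms with $\nabla h$ cancel, and
\[
s-\lambda b^2-(1-b^2)(s-\lambda)=\lambda-2\lambda b^2+sb^2=h(Pe,Pe).
\]
This is \eqref{e:lambda}. For the largest principal curvature every inequality
is reversed.
\end{proof}

We draw a lower and an upper bound from this, with a bound for the speed in
between.

\begin{lem}\label{lem:lower}
If $M_0$ is convex, its smallest principal curvature $\lambda$ is positive for
$0<t<t_*$, and $\min_{M_t}\lambda$ is nondecreasing.
\end{lem}

\begin{proof}
On a compact time interval, the right side of \eqref{e:lambda} is at least
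$-C|\lambda|$. So $\lambda$ cannot reach the barrier
$-\varepsilon e^{(C+1)t}$, for any $\varepsilon>0$, and hence $\lambda\geq0$.

Since $\lambda$ is locally Lipschitz, a function touching it from below has
bounded gradient at the contact point. Thus
$(\partial_t-\LL)\lambda\geq-C\lambda$ in the viscosity sense. Locally,
$\LL-\partial_t$ is $\sum_ae_a^2$ plus a vector field. By Bony's strong maximum
principle \cite{Bo}, the zero set of a nonnegative supersolution of such an
operator is invariant under the flows of the $e_a$. (The proof uses only
comparison with smooth barriers; see \cite{BD} for viscosity solutions.)

Fix $t>0$ and suppose that $N=\{\lambda(\cdot,t)=0\}$ is nonempty. It omits the
point of $M_t$ farthest from the origin. Hence $\partial N$ is nonempty,
compact, nowhere dense, and invariant under the same flows. At a maximum point
of $|X|^2$ on $\partial N$ we have $e_a|X|^2=0$ and $e_a^2|X|^2\leq0$. As
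$\sum_a\nabla_{e_a}e_a\in\HH$ by \eqref{structure}, it follows that
\[
0\geq\Delta_\HH|X|^2=2m-2F\langle X,\nu\rangle.
\]
So $\sum_a\langle[e_a,Je_a],T\rangle=-2F\neq0$ at that point. By Chow's theorem
its orbit contains an open set, which is impossible for a subset of
$\partial N$. Therefore $\lambda>0$.

For the monotonicity it is enough, by comparison with constants, to check that
the right side of \eqref{e:lambda} is positive when $\lambda>0$. Write
$Pe=\varepsilon w$ with $w\in\HH$ a unit vector and $0\leq\varepsilon\leq1$.
Put $\alpha=h(w,w)\geq\lambda$ and $\beta=h(Jw,Jw)$. The right side is
$\lambda\big(S-2\lambda\varepsilon^2(\beta-\alpha)\big)$, and
$S\geq\alpha^2+\beta^2$. Positivity is clear if $\beta\leq\alpha$. Otherwise it
follows from
\[
\alpha^2+\beta^2-2\alpha(\beta-\alpha)=(\beta-\alpha)^2+2\alpha^2.\qedhere
\]
\end{proof}

The next lemma is Tso's argument \cite{Ts}.

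\begin{lem}\label{lem:tso}
Suppose that $F\geq0$, and that a smooth function $\psi$ satisfies
$0<2r\leq\psi\leq R$ and $(\partial_t-\LL)\psi\geq S\psi-C_1(1+F)$. Then $F$ is
bounded in terms of $n,r,R,C_1$ and $\max_{M_0}F$.
\end{lem}

\begin{proof}
Take $K$ with $F<K(\psi-r)$ at $t=0$. At a first contact point,
\eqref{e:F} gives
\[
0\geq(\partial_t-\LL)\big(K(\psi-r)-F\big)\geq K\big(rS-C_1(1+F)\big),
\]
so that $rF^2\leq mC_1(1+F)$. Since $F\geq Kr$ there, this is impossible for
large $K$.
\end{proof}

For the mean curvature flow of a convex hypersurface this would already bound
$h$. Here $F$ says nothing about $h(T,T)$, and one more estimate is required.

\begin{lem}\label{lem:upper}
Suppose that, for $0\leq t<t_1$, the hypersurface $M_t$ is convex, encloses the
ball $B(z_0,2r)$, and lies in $B(z_0,R)$. Then $|h|$ is bounded on $[0,t_1)$ in
terms of $n,r,R,t_1$ and $\max_{M_0}|h|$.
\end{lem}

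\begin{proof}
Let $\psi=\langle X-z_0,\nu\rangle$. By \eqref{e:supp} and Lemma
\ref{lem:tso}, $F$ is bounded by some $F_1$. Let $\lambda$ be the largest
principal curvature and $e$ a unit eigenvector for it. Then
\[
\lambda|\phi e|=\lambda|Pe|=|PAe|\leq\sqrt S,\qquad
\lambda^2h(Pe,Pe)\leq SF_1.
\]
The plane spanned by the top two principal directions contains a unit vector of
$\HH$, so the second largest principal curvature is at most $F$. As
$\phi e\perp e$, this gives $|A\phi e|\leq F_1|\phi e|$, and hence
\[
\lambda|\nabla_{\phi e}\psi|=\lambda|\langle X-z_0,A\phi e\rangle|
\leq RF_1\sqrt S.
\]

Let $f=K_0e^{\Lambda t}(\psi-r)$, with $\Lambda>0$ and with $K_0\geq4F_1/r$ so
large that $f>\lambda$ at $t=0$. At a first contact point, apply Proposition
\ref{prop:eig} and \eqref{e:supp}, and divide by $K_0e^{\Lambda t}$:
\[
\Lambda(\psi-r)+S\psi-2F_1-4RF_1\sqrt S\leq S(\psi-r)+\tfrac r2S.
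\]
Consequently
\[
\Lambda r\leq2F_1+4RF_1\sqrt S-\tfrac r2S\leq2F_1+8R^2F_1^2/r.
\]
For larger $\Lambda$ there is no contact, and $0\leq h\leq fg$.
\end{proof}

We now prove Theorem \ref{thm:1}. By Lemma \ref{lem:lower} and Hadamard's
theorem, the $M_t$ bound a decreasing family of convex bodies $\Omega_t$. Their
intersection $\Omega_*$ has empty interior. Otherwise Lemma \ref{lem:upper} and
Proposition \ref{prop:reg} would continue the solution past $t_*$.

For $t\geq t_*/2$ all principal curvatures exceed a fixed number $1/R_0$. By
Blaschke's rolling theorem, $\Omega_t$ is an intersection of closed balls of
radius $R_0$, and so is $\Omega_*$. If such a ball contains two points at
distance $2d>0$, it contains the ball of radius $R_0-\sqrt{R_0^2-d^2}$ about
their midpoint. Hence $\Omega_*$ is a single point, and Theorem \ref{thm:1} is
proved.

\section{Nearly spherical case}

We turn to Theorem \ref{thm:2}. On a level set of $u_Q$ we have
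\[
F=\frac{\sum_aD^2u_Q(e_a,e_a)}{|Du_Q|}=\frac{2m}{|Du_Q|}.
\]
Thus the hypersurfaces $\{u_Q=1-2mt\}=\sqrt{1-2mt}\,E_Q$ solve \eqref{flow},
which is the first assertion. The second is obtained by an improvement of
flatness argument, in the manner of De Giorgi. It rests on a linear lemma and a
nonlinear one.

Let $\mathcal P$ be the space of real parts of holomorphic polynomials of
degree at most two, with any fixed norm, and let $\sigma=\min\{3,2+4/m\}>2$.

\begin{lem}\label{lem:linear}
There is $C_0=C_0(n)$ with the following property. Let $0<\theta\leq\frac12$,
and let $w$ be a smooth solution of $(\partial_t-\Delta_\HH)w=0$ on the
shrinking spheres $|z|=\rho=\sqrt{1-2mt}$, $\theta\leq\rho<1$, with $|w|\leq1$.
Then there is $\pi\in\mathcal P$ such that $\|\pi\|\leq C_0$ and
$|w-\pi|\leq C_0\theta^\sigma$ on $|z|=\theta$.
\end{lem}

\begin{proof}
On the unit sphere $\Delta_\HH=\Delta-T^2$. On spherical harmonics of bidegree
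$(p,q)$ it therefore acts as multiplication by
\[
-(p+q)(p+q+m)+(p-q)^2=-m(p+q)-4pq
\]
(cf.\ \cite{Fo}). Since $\partial_t=-m\rho^{-1}\partial_\rho$, we have
\[
w=\sum_{p,q}\rho^{\,p+q+4pq/m}\,Y_{pq}(z/|z|).
\]
Letting $\rho\to1$ shows that each $Y_{pq}$ has mean square at most $1$. Its
supremum is then bounded by a polynomial in $p+q$. The terms with $pq=0$ and
$p+q\leq2$ add up to an element $\pi\in\mathcal P$. Every other exponent is at
least $\max\{\sigma,p+q\}$, and summing the series at $\rho=\theta$ gives the
estimate.
\end{proof}

Fix $\theta\in(0,\frac14]$ with $C_0\theta^\sigma\leq\theta^2/8$, and put
$t_1=(1-\theta^2)/(2m)$. We call a closed convex hypersurface
\emph{$(Q,\delta)$-flat} if its principal curvatures lie in $[\frac12,2]$ and
$|u_Q-1|\leq\delta$ on it. For such initial data, \eqref{caloric} and the
maximum principle give
\begin{equation}\label{trap}
|u_Q(X)-1+2mt|\leq\delta\qquad(0\leq t<t_*).
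\end{equation}

\begin{lem}\label{lem:step}
There are $\eta,C>0$, depending only on $n$, such that the following holds
whenever $M_0$ is $(Q,\delta)$-flat with $\|Q\|\leq\eta$ and
$0<\delta\leq\eta$. The solution exists on $[0,t_1]$, with principal curvatures
in $[\frac12,C]$, and there are $z',\theta',Q'$ with
\[
|z'|+|\theta'-\theta|+\|Q'-Q\|\leq C\delta,\qquad0<\theta'\leq\tfrac12,
\]
such that $(M_{t_1}-z')/\theta'$ is $(Q',\delta/2)$-flat.
\end{lem}

\begin{proof}
For small $\eta$, the hypersurface $M_0$ lies in a thin shell about the unit
sphere. It encloses a ball of radius $\frac12$ by the rolling theorem, so it
encloses the inner boundary of the shell. By \eqref{trap}, $M_t$ encloses
$B(0,\theta/2)$ as long as $t\leq t_1$. Lemmas \ref{lem:lower} and
\ref{lem:upper} and Proposition \ref{prop:reg} now give existence on $[0,t_1]$
and the curvature bounds.

We claim that, for small $\eta$, the principal curvatures of $M_{t_1}/\theta$
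lie in $[\frac34,\frac32]$, and there is $\pi\in\mathcal P$ with
$\|\pi\|\leq C_0$ and
\begin{equation}\label{improve}
|u_Q-\theta^2-\delta\pi|\leq\theta^2\delta/4\qquad\text{on }M_{t_1}.
\end{equation}
If not, take counterexamples with $Q_i\to0$ and $\delta_i\to0$, and set
$w_i=(u_{Q_i}(X)-1+2mt)/\delta_i$. By \eqref{caloric}, \eqref{trap} and
Proposition \ref{prop:reg}(2), all derivatives of the curvature and of $w_i$
are bounded on compact subintervals of $(0,t_1]$, uniformly in $i$. Written as
radial graphs, the flows converge smoothly on these subintervals to the
shrinking sphere. A subsequence of the $w_i$ converges smoothly to a function
$w$ as in Lemma \ref{lem:linear}. With the $\pi$ of that lemma, the claim holds
for large $i$ in the subsequence, a contradiction.

Completing the square, we may write
\[
u_Q(z)-\theta^2-\delta\pi(z)=u_{Q'}(z-z')-\theta'^2,
\]
where $z'$, $\theta'-\theta$ and $Q'-Q$ are $O(\delta)$. After a further
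decrease of $\eta$, the lemma follows on dividing \eqref{improve} by
$\theta'^2$.
\end{proof}

Choose $\eta_0$ with $(1+2C)\eta_0\leq\eta$. Lemma \ref{lem:step} can then be
iterated indefinitely. It produces $(Q_k,\delta_k)$-flat hypersurfaces
$M^{(k)}$, with $\delta_k=2^{-k}\delta$, and the $Q_k$ converge to a form $Q_*$
with $\|Q_k-Q_*\|\leq2C\delta_k$. The flows $M^{(k)}_t$, $0\leq t\leq t_1$, are
rescalings of consecutive pieces of the original flow. These pieces exhaust
$[0,t_*)$, because their diameters tend to zero.

Let $z_*^{(k)}$ and $t_*^{(k)}$ be the extinction point and time of $M^{(k)}$.
The points are bounded and satisfy
$|z_*^{(k)}|\leq C\delta_k+\frac12|z_*^{(k+1)}|$, so $z_*^{(k)}=O(\delta_k)$.
Letting $t\to t_*^{(k)}$ in \eqref{trap} gives $2mt_*^{(k)}=1+O(\delta_k)$. By
\eqref{trap} again, during the $k$-th piece the hypersurfaces on the left of
\eqref{rescaled} satisfy $u_{Q_*}=1+O(\delta_k)$. They are convex and enclose a
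fixed ball about the origin. All derivatives of their curvature are bounded, by
Proposition \ref{prop:reg}(2) applied to two consecutive pieces. They therefore
converge to $E_{Q_*}$ in $C^\infty$ as radial graphs, and Theorem \ref{thm:2}
is proved.

\section{Reinhardt case}

By uniqueness, the Levi flow preserves torus invariance. As in \cite{BE,DS}, we
read the geometry of $M_\Sigma$ from $\Sigma$ in the coordinates
$\xi_j=\log|z_j|$. In the holomorphic coordinates $\log z_j$ we have
$\HH=T\Sigma\oplus iT\Sigma$, and the Euclidean metric is the Hermitian
extension of $\gamma=\sum_je^{2\xi_j}d\xi_j^2$. If $\rho(\xi)$ is a defining
function of $\Sigma$, the Levi form is a positive multiple of the Hessian
$\rho_{\xi\xi}$ restricted to $T\Sigma$, and
\begin{equation}\label{e:log}
F=\frac{\tr_\gamma\big(\rho_{\xi\xi}|_{T\Sigma}\big)}{|d\rho|_\gamma}.
\end{equation}
In particular, $M_\Sigma$ is strictly pseudoconvex exactly when $\Sigma$ is
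uniformly convex.

\begin{proof}[Proof of Theorem \ref{thm:3}(1)]
By \eqref{e:F}, $F\geq\min_{M_0}F>0$. So the generating curves $\Sigma_t$ stay
convex and move inward. They remain in a compact set, on which \eqref{e:log}
shows that their curvature is comparable to $F$. Their curvature therefore has
a positive lower bound. As in the proof of Theorem \ref{thm:1}, they either
contract to a point or all enclose a fixed disc, say with center $(a_1,a_2)$.
We must exclude the second case.

The two principal curvatures of $M_t$ along the torus orbits are at most
$1/|z_1|$ and $1/|z_2|$ in modulus, and the third principal direction lies in
$\HH$. Hence $|h|\leq F+C$. Take
$Y=\big((\xi_1-a_1)z_1,(\xi_2-a_2)z_2\big)$. Then
\[
\psi=\langle Y,\nu\rangle
=\frac{\sum_j(\xi_j-a_j)\rho_{\xi_j}}{|d\rho|_\gamma}
\]
lies between two positive constants, and \eqref{e:psi} gives
$(\partial_t-\LL)\psi\geq S\psi-C(1+F)$. Lemma \ref{lem:tso} bounds $F$, and
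hence $h$, on $[0,t_*)$. By Proposition \ref{prop:reg}, this contradicts the
maximality of $t_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}(2)]
Let $\chi$ be a smooth, convex, nondecreasing, unbounded function on
$[0,\infty)$ that vanishes on $[0,1]$. For $0\leq\varepsilon\leq1$ put
\[
\Sigma^\varepsilon=\big\{\xi_1+\xi_2+\tfrac12\xi_2^2-\xi_n+\chi(|\xi|^2)
+\varepsilon|\xi|^2=0\big\}.
\]
The defining function is convex, proper, and negative somewhere. So this is a
smooth family of closed convex hypersurfaces, uniformly convex for
$\varepsilon>0$.

The flows of the $M_{\Sigma^\varepsilon}$ exist on a common time interval, with
uniform bounds on all derivatives. Indeed, let $K-1$ bound their initial values
of $|h|$. As long as $|h|\leq K$ and $t\leq1$, Proposition \ref{prop:reg}(1)
and \eqref{e:h} bound $|\nabla_th|$ independently of $\varepsilon$. Hence
$|h|\leq K$ persists for a fixed time.

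Near the origin and for small $t$, write $\Sigma_t^\varepsilon$ as a graph
$\xi_n=v^\varepsilon(\xi_1,\dots,\xi_{n-1},t)$. By \eqref{e:log}, each
$v=v^\varepsilon$ satisfies
\[
\partial_tv=\sum_{i,j<n}\gamma^{ij}v_{ij},\qquad
\gamma_{ij}=e^{2\xi_i}\delta_{ij}+e^{2v}v_iv_j.
\]
At $t=0$ we have $v^0=\xi_1+\xi_2+\frac12\xi_2^2$. Along the $\xi_1$-axis, the
matrix $(\gamma_{ij})$ is block diagonal, with
\[
\gamma_{11}=2e^{2\xi_1},\qquad\gamma_{12}=e^{2\xi_1},\qquad
\gamma_{22}=1+e^{2\xi_1}.
\]
So $\partial_tv^0=\gamma^{22}=2/(2+e^{2\xi_1})$ there. Differentiating twice in
$\xi_1$ gives $\partial_tv^0_{11}(0,0)=-\frac8{27}$, while $v^0_{11}(0,0)=0$.
The uniform bounds now yield
\[
v^\varepsilon_{11}(0,t)\leq C\varepsilon-\tfrac8{27}t+Ct^2.
\]
Fix a small $t>0$, and then a sufficiently small $\varepsilon>0$. The right
side is negative, so the Levi form at time $t$ has a negative eigenvalue,
although $M_{\Sigma^\varepsilon}$ is strictly pseudoconvex.
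\end{proof}

\end{document}
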